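\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{On Artin's Conjecture for Three Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $\Q_p$ and let $f_1,f_2,f_3$ be quadratic forms over $K$ in $n$ variables. Artin's conjecture predicts that the system
\[f_1=f_2=f_3=0\]
has a non-trivial solution over $K$ whenever $n\ge 13$. We prove this for every $K$. Earlier proofs needed a large residue field and left out, among others, the fields $\Q_2$, $\Q_3$, $\Q_5$ and $\Q_7$. Together with a theorem of Kim and Yeon, the result shows that a smooth complete intersection of three quadrics over $\Q$ in at least $13$ variables has a rational point as soon as it has a real point.
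\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ whose residue field has $q$ elements. A conjecture of E. Artin asserts that forms of degrees $d_1,\dots,d_r$ over $K$ in more than $d_1^2+\dots+d_r^2$ variables have a non-trivial common zero. Terjanian \cite{Ter} disproved it with a quartic form, but no counterexample is known for systems of quadratic forms, where the prediction is that $4r+1$ variables suffice. This was proved for $r=1$ by Hasse \cite{Has}, and for $r=2$ by Demyanov \cite{Dem} (see also \cite{BLM}). Heath-Brown (cf. Theorem 1 in \cite{HB}) proved it for all $r$ under the condition $q\ge(2r)^r$.

This paper settles the case $r=3$. Consider the system
\begin{equation}\label{system}
f_1(X_1,\dots,X_n)=f_2(X_1,\dots,X_n)=f_3(X_1,\dots,X_n)=0,
\end{equation}
where the $f_j$ are quadratic forms over $K$. Birch and Lewis \cite{BL} showed that $n\ge13$ suffices when $q$ is odd and large. Schuur \cite{Sch} extended this to odd $q\ge 11$, and Heath-Brown (cf. Corollary 1 in \cite{HB}) to all $q\ge37$. For $\Q_p$ with $p\le 7$ the best result was that $n\ge17$ suffices, a consequence of the work of Heath-Brown and Leep \cite{Leep} on $p$-adic function fields (cf. \cite{ICM}).

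The arguments of \cite{BL,Sch,HB} normalize the system and then find a non-singular zero over the residue field. We use the same normalization, but we study what the reduction looks like when all its zeros are singular. Propositions \ref{rankone} and \ref{ranktwo} restrict such zeros so much that the reduction must depend on only eight or nine variables. The other variables then allow us to lift a suitable singular zero, which is found by the Chevalley--Warning theorem. The proof covers all $q$ and involves no machine computation.

\begin{thm}\label{main}
Let $K$ be any finite extension of $\Q_p$. If $n\ge13$, then the system \eqref{system} has a non-trivial solution over $K$.
\end{thm}

The bound is sharp, as one sees by taking three copies of an anisotropic quaternary form in disjoint sets of variables.

Theorem \ref{main} also has a global consequence. Kim and Yeon recently proved (cf. Theorem 1.1 in the preprint \cite{KY}) that a smooth complete intersection of $r$ quadrics over $\Q$ in at least $4r+1$ variables has a rational point, provided that it has a real point and a $\Q_p$-point for every $p\le(2r)^r$. Conjecture 1.1 there says that the $p$-adic hypothesis is superfluous, and they note that for $r=3$ only the primes $2,3,5,7$ remain.

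\begin{thm}\label{global}
Let $n\ge13$ and let $X\subset\mathbb{P}^{n-1}$ be a smooth complete intersection of three quadrics over $\Q$. If $X$ has a real point, then it has a rational point.
\end{thm}

\begin{proof}
By Theorem \ref{main}, $X(\Q_p)\neq\emptyset$ for every $p$. Now apply the theorem of Kim and Yeon with $r=3$.
\end{proof}

\section{Normalization}\label{normalization}

Let $\OO$ be the ring of integers of $K$, let $\pi$ be a uniformizer, and let $k=\F_q$ be the residue field. For the rest of the paper we assume that \eqref{system} has no non-trivial solution and that $n=13$, which is achieved by setting any further variables equal to zero. Our goal is a contradiction. The following normalization goes back to Birch and Lewis \cite{BL}.

Write $f=(f_1,f_2,f_3)$. The determinant of the Hessian matrix of $\sum\lambda_jf_j$ is a ternary form in $\lambda$; let $\Delta(f)$ be its discriminant. This is a homogeneous polynomial over $\mathbb{Z}$ in the coefficients of $f$, invariant under $\mathrm{SL}_{13}\times\mathrm{SL}_3$. It is not identically zero. Indeed, in characteristic zero the hypersurface of singular symmetric matrices is smooth away from the matrices of corank at least two. These have codimension three among all symmetric matrices, so a general plane section is smooth by Bertini's theorem.

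The primitive vectors of $\OO^{13}$ form a compact set, so every system close enough to $f$ also lacks a non-trivial solution. We may therefore assume that $\Delta(f)\ne0$. Let $M\in\mathrm{GL}_{13}(K)$ and $E\in\mathrm{GL}_3(K)$. By invariance and homogeneity, replacing $f(X)$ by $Ef(MX)$ adds
\[\frac{\deg\Delta}{39}\,(6\ord\det M+13\ord\det E)\]
to $\ord\Delta$. Among the systems obtained in this way which have coefficients in $\OO$, we take $f$ to be one with $\ord\Delta$ least. Thus, if the three forms $\pi^{-d_j}f_j(\pi^{a_1}X_1,\dots,\pi^{a_{13}}X_{13})$ have coefficients in $\OO$, then
\begin{equation}\label{minimal}
6(a_1+\dots+a_{13})\ge13(d_1+d_2+d_3).
\end{equation}
We remain free to apply elements of $\mathrm{GL}_{13}(\OO)\times\mathrm{GL}_3(\OO)$, and will do so without comment.

\section{Classification of Zeros}\label{zeros}

Let $Q$ be a quadratic form on a finite-dimensional $k$-vector space $V$, with polar form $B(x,y)=Q(x+y)-Q(x)-Q(y)$. Its radical is the subspace
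\[\rad Q=\{x\in V: Q(x)=0,\ B(x,V)=0\},\]
and its rank is the codimension of $\rad Q$. A zero of $Q$ is singular if it lies in $\rad Q$. By a plane we always mean a two-dimensional subspace.

Consider a family of forms $Q_\lambda$ depending linearly on $\lambda\in\Lambda$. It is a pencil if $\dim\Lambda=2$ and a net if $\dim\Lambda=3$. Its members are indexed by the points $[\lambda]$ of $\mathbb{P}(\Lambda)$. We write $B_\lambda$ and $R_\lambda$ for the polar form and the radical of $Q_\lambda$, and put $R_\Lambda=\bigcap_\lambda R_\lambda$. The \emph{order} of the family is the codimension of $R_\Lambda$. A common zero is singular if it lies in the radical of some member. Let $w(\Lambda)$ be the least codimension of a subspace on which all members vanish, and define $w(Q)$ in the same way for one form. Two simple facts will be used often. Vectors in the radicals of two different members of a pencil are orthogonal for the whole pencil. Two common zeros which are orthogonal for a family span a subspace of common zeros.

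Now let $Q_1,Q_2,Q_3$ be the reductions of $f_1,f_2,f_3$. They generate a net $Q_\lambda$, $\lambda\in k^3$, on $V=k^{13}$, which we simply call the net. Let $U=R_1\cap R_2\cap R_3$ and let $N=13-\dim U$ be its order. The \emph{rank} of a zero $x$ of the net is the dimension of the span of the linear forms $B_j(x,\cdot)$. A zero of rank three would lift to a solution of \eqref{system} by Hensel's lemma, so \emph{the net has no zero of rank three}. The zeros of rank zero are the vectors of $U$. A zero of rank one lies in $R_\Lambda$ for a unique pencil $\Lambda$, and a zero of rank two lies in the radical of a unique member.

We also need some information modulo $\pi^2$. Lift $\lambda\in k^3$ to $\OO^3$ and let $f_\lambda$ be the corresponding combination of the $f_j$. For $x\in R_\lambda$ define
\[P_\lambda(x)=\pi^{-1}f_\lambda(\tilde x)\bmod\pi,\]
where $\tilde x\in\OO^{13}$ lifts $x$. This does not depend on $\tilde x$, and it is a quadratic form on $R_\lambda$. Changing the lift of $\lambda$ changes $P_\lambda$ by a form of the net, so its values at zeros of the net are unaffected. In particular $P_\lambda|_U$ is well defined and linear in $\lambda$.

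Part (i) of the next lemma is due to Birch and Lewis (cf. Lemma 12 in \cite{BL}).

\begin{lemma}\label{min}
Let $\Lambda\subset k^3$ be a subspace of dimension $m\ge1$.
\begin{enumerate}
\item[(i)] We have $w(\Lambda)\ge2m+1$.
\item[(ii)] Suppose that the net and all $P_\lambda$ with $\lambda\in\Lambda$ vanish on a subspace $W\subset R_\Lambda$. Then $W$ has codimension at least $2m+7$ in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $Q_1,\dots,Q_m$ generate $\Lambda$ and vanish on the subspace $W$ given by $X_1=\dots=X_c=0$. Multiply $X_1,\dots,X_c$ by $\pi$. Then $f_1,\dots,f_m$ become divisible by $\pi$, and \eqref{minimal} gives $6c\ge13m$. In the situation of (ii), all three forms become divisible by $\pi$ and $f_1,\dots,f_m$ become divisible by $\pi^2$. Hence $6c\ge13(m+3)$.
\end{proof}

\section{Some Classical Results}\label{classical}

We collect here what is needed about quadratic forms over $k$. The standard facts can be found in Chapter 6 of \cite{LN}. In this section $V$ is any finite-dimensional space.

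\begin{lemma}[The Chevalley--Warning Theorem]\label{CW}
If $\dim V>2m$, then the number of common zeros of $m$ quadratic forms on $V$ is divisible by $p$. In particular there is a non-trivial one.
\end{lemma}

\begin{cor}\label{sumzero}
Let $q=2$ and $\dim V\ge 2m+2$, and let $X$ be the set of non-trivial common zeros of $m$ quadratic forms. Then $\#X$ is odd, every hyperplane contains an odd number of elements of $X$, and the elements of $X$ add up to zero.
\end{cor}

\begin{proof}
Apply Lemma \ref{CW} to $V$ and to its hyperplanes. It follows that every linear form takes the value $1$ an even number of times on $X$, which gives the last claim.
\end{proof}

A form $Q$ of rank $\rho$ is split of even rank, of odd rank, or elliptic of even rank. Accordingly put $\epsilon(Q)=1,0,-1$. Then $w(Q)=(\rho+1-\epsilon(Q))/2$ and
\begin{equation}\label{bias}
\gamma(Q):=q^{1-\dim V}\#\{x:Q(x)=0\}-1=\epsilon(Q)(q-1)q^{-\rho/2}.
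\end{equation}
Let $H$ be a hyperplane. If $\rad Q\not\subset H$, then $Q|_H$ has the same $\rho$ and $\epsilon$ as $Q$. If $\rad Q\subset H$, then $Q|_H$ has rank $\rho-1$, unless $H=v^\perp$ for a non-singular zero $v$. In that case $Q|_H$ has radical $\rad Q+\spn v$, rank $\rho-2$ and the same $\epsilon$ as $Q$. As in Section 3 of \cite{HB}, zeros of a family will be counted by the identity
\begin{equation}\label{identity}
q^m\,\mathbf{1}_{v=0}=1+\sum_{[\lambda]\in\mathbb{P}(k^m)}(q\,\mathbf{1}_{\lambda\cdot v=0}-1),\qquad v\in k^m.
\end{equation}

\begin{cor}\label{orders}
Every member of the net has rank at least four, and is elliptic if its rank is four. Every pencil in the net has order at least six, and $N\ge8$.
\end{cor}

\begin{proof}
Use Lemma \ref{min}(i) and the formula for $w(Q)$. A family of dimension $m$ and order greater than $2m$ has a zero outside its radical by Lemma \ref{CW}, so its order exceeds $w(\Lambda)$.
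\end{proof}

Call $Q$ \emph{definite} if all its zeros are singular, and \emph{indefinite} otherwise. The definite forms are those of rank at most one and the elliptic forms of rank two. For $q=2$, a form has rank at most one exactly when its polar form vanishes, and we then call it \emph{additive}.

\begin{lemma}\label{affine}
Let $S\subset V$ be a subspace and let $y\in V\setminus S$.
\begin{enumerate}
\item[(i)] If $Q$ is indefinite, then its non-singular zeros span $V$.
\item[(ii)] If $Q$ is indefinite on $\spn y+S$, in particular if it is indefinite on $S$, then there is $y'\in y+S$ with $Q(y')=0$ and $B(y',S)\ne0$.
\item[(iii)] If $Q|_S$ has rank at least two, then $Q$ has a zero in $y+S$.
\end{enumerate}
\end{lemma}

\begin{proof}
An indefinite form can be written as $st+Q'(z)$. Its non-singular zeros $(0,1,0)$ and $(1,-Q'(z),z)$ span $V$. This proves (i). For (ii), apply (i) on $\spn y+S$ and use $B(y',y')=2Q(y')=0$. For (iii), choose a plane in $S$ on which $B$ is non-degenerate and complete the square. A non-degenerate binary form represents every element of $k$.
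\end{proof}

\begin{lemma}\label{three}
A pencil with three definite members has order at most two. A pencil with three elliptic members of rank $2m$ has order at most $3m-1$.
\end{lemma}

\begin{proof}
Take $m=1$ in the first case. Scale the three members so that their sum is zero. Each is the pull-back of the elliptic form on $k^{2m}$ under a linear map. The kernel of the resulting map $V\to k^{6m}$ lies in the radical of the pencil. Its image consists of zeros of the orthogonal sum of three elliptic forms. This sum is elliptic of rank $6m$, so the image has dimension at most $3m-1$.
\end{proof}

\begin{lemma}\label{determine}
Let $w(Q)\ge3$ and let $D$ be a quadratic form which vanishes at all non-singular zeros of $Q$. Then $D$ is a multiple of $Q$, except possibly when $q=2$ and $Q$ has rank four.
\end{lemma}

\begin{proof}
Write $Q=st+Q'(z)$, so that $w(Q')\ge2$. After subtracting a multiple of $Q$ we have $D=sL_1(z)+tL_2(z)+D'(z)$. Evaluating at $(1,-Q'(z),z)$ gives
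\[L_1(z)+D'(z)=Q'(z)L_2(z)\quad\text{for all }z.\]
It is enough to show that $L_2=0$. Then $L_1=0$ by symmetry, and so $D'=0$.

If $Q'$ is indefinite, evaluate $D$ at $(0,t,z)$ for $t=0,1$ and $z$ a non-singular zero of $Q'$. This gives $L_2(z)=0$, and $L_2=0$ by Lemma \ref{affine}(i). Otherwise $Q$ has rank four, and we may assume that $q\ge3$. A polynomial of degree at most two is then determined by its values. Suppose that $L_2\neq0$. Restricting the displayed identity to $L_2=0$ shows that $D'$ vanishes on $\ker L_2$. Restricting it to $L_2=1$ and comparing quadratic parts shows that $Q'=D'$ on $\ker L_2$. This contradicts $w(Q')\ge2$.
\end{proof}

The excepted case will need separate attention. Let $q=2$ and let $Q$ be elliptic of rank four with radical $R$. On $V/R$ it is equivalent to $\sum_{i<j\le4}X_iX_j$. Hence it has five non-trivial zeros $v_1,\dots,v_5$ there. They span $V/R$, their only linear relation is $\sum v_i=0$, and $B(v_i,v_j)=1$ for $i\ne j$. We call the corresponding cosets $F_1,\dots,F_5$ of $R$ the \emph{fibres} of $Q$.

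Lastly, we bound the number of zeros of a pencil which vanishes on no plane. Write $[m]=(q^m-1)/(q-1)$ for an integer $m\ge0$.

\begin{lemma}\label{cap}
Suppose that a pencil on a space of dimension $d\ge1$ vanishes on no plane, and let $\nu$ be the number of its projective zeros. Then $\nu\le[d-1]+1$. If $q=2$, then $\nu\le6$ for $d=4$ and $\nu\le11$ for $d=5$.
\end{lemma}

\begin{proof}
Each of the $[d-1]$ projective lines through a given zero contains at most one other zero. Now let $q=2$ and $d\ge4$. The non-trivial zeros form a sum-free set. By a theorem of Davydov and Tombak \cite{DT}, a sum-free subset of $\F_2^d$ with more than $5\cdot2^{d-4}$ elements is disjoint from some hyperplane $H$. In that case some member $Q$ is not additive on $H$, since $\dim H\ge3$. Choose a plane in $H$ on which its polar form is non-zero. On each coset of this plane the four values of $Q$ add up to $1$. So $\nu\le\frac34\cdot2^{d-1}$ in every case. Finally, $\nu$ is odd for $d=5$ by Lemma \ref{CW}.
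\end{proof}

\section{Zeros of Rank One}\label{sec-one}

In this section and the next we use only Lemma \ref{min}(i) and the absence of zeros of rank three. We replace $V$ by $V/U$, so that $\dim V=N$.

\begin{prop}\label{rankone}
If the net has a zero of rank one, then $q=2$, $N=8$, and there is no other zero of rank one in $V/U$.
\end{prop}

Let $x$ be a zero of rank one. We may assume that $x\in R_\Lambda$, where $\Lambda$ is generated by $Q_1$ and $Q_2$. Put $\ell=B_3(x,\cdot)\ne0$ and $H=\ker\ell$. Translation by $tx$ does not affect $Q_1$ and $Q_2$, and it adds $t\ell$ to both $Q_3$ and $B_3(y,\cdot)$. Since there is no zero of rank three, we obtain the following.
\begin{enumerate}
\item[(a)] Every non-singular zero $y$ of $\Lambda$ lies in $H$. Otherwise some $y+tx$ would be a zero of rank three.
\item[(b)] If $y\in H$ is a zero of the net, then $B_1(y,\cdot)$, $B_2(y,\cdot)$ and $\ell$ are linearly dependent. Otherwise $y$ or $y+x$ would have rank three.
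\end{enumerate}
Two auxiliary results come first.

\begin{lemma}\label{qtwo}
We have $q=2$, and $\Lambda$ has a member of rank four.
\end{lemma}

\begin{proof}
Average \eqref{identity} over $V\setminus H$. By (a), every zero of $\Lambda$ in this set lies in some $R_\lambda$. Hence $1\le\sum_{[\lambda]\in\mathbb{P}(\Lambda)}\delta_\lambda$, where
\[\delta_\lambda=q^2\,\frac{\#(R_\lambda\setminus H)}{\#(V\setminus H)}-\frac{q\gamma(Q_\lambda)-\gamma(Q_\lambda|_H)}{q-1}.\]
Let $\rho$ be the rank of $Q_\lambda$. If $R_\lambda\not\subset H$, then $\delta_\lambda=q^{2-\rho}-\gamma(Q_\lambda)$. If $R_\lambda\subset H$, then $|\delta_\lambda|$ is $0$ or $q^{-\lfloor(\rho-1)/2\rfloor}$. In both cases $\delta_\lambda\le q^{-1}$ for $\rho=4$ and $\delta_\lambda\le q^{-2}$ for $\rho\ge5$. By Lemma \ref{three} and Corollary \ref{orders}, at most two members have rank four. So the sum is at most $(3q-1)/q^2$, which is less than $1$ for $q\ge3$. For $q=2$ it is at most $3/4$ if no member has rank four.
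\end{proof}

\begin{lemma}\label{ordersix}
The pencil $\Lambda$ has order six.
\end{lemma}

\begin{proof}
By Corollary \ref{orders} we only need the upper bound. Let $Q_1$ have rank four, radical $R$ and fibres $F_i$, and put $R'=R\cap H$. Each non-empty set $A_i=F_i\setminus H$ is a coset of $R'$. At least two of the $A_i$ are non-empty. If $R\not\subset H$ then all five are, and they form a basis of $V/R'$. By (a) and Lemma \ref{affine}(ii), $Q_2$ is definite on the span of each non-empty $A_i$. In particular $Q_2|_{R'}$ is definite. Let $R''$ be its radical.

First assume that $Q_2|_{R'}$ has rank two. Then every non-empty $A_i$ contains zeros of $\Lambda$, and by (a) each of these lies in the radical of $Q_2$ or of $Q_1+Q_2$. Vectors in different fibres are not orthogonal for $B_1$. So all these zeros lie in the same radical, which we may take to be $R_2$. Together with such a zero $y$, every vector of $y+R''$ is a zero, and therefore $R''\subset R_2$. If $R\not\subset H$, then $R_2$ also contains a basis of $V/R'$, and $Q_2$ has rank at most two. This is impossible, so $R'=R$. Thus $R''\subset R_\Lambda$ has codimension six.

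Second assume that $Q_2|_{R'}$ is additive and $R\not\subset H$. As $Q_2$ is definite on the span of $A_i$ and vanishes on $R''$, we have $B_2(A_i,R'')=0$. The $A_i$ span $V$, so $R''\subset R_\Lambda$. Its codimension is at most six.

It remains to exclude the case where $R\subset H$ and $Q_2|_R=z^2$ for a linear form $z$ on $R$. Here $z\neq0$, since $w(\Lambda)\ge5$. The linear form $L_i=z+B_2(y,\cdot)|_R$ does not depend on the choice of $y\in F_i$, and
\[Q_2(y+r)=Q_2(y)+L_i(r)\quad(r\in R),\qquad L_1+\dots+L_5=z.\]
We have $L_i\ne z$. Otherwise $Q_2$ would be additive on the subspace $R\cup F_i$ of codimension three, giving $w(\Lambda)\le4$. Consequently at least two of the $L_i$ are non-zero.

Suppose that $L_i\ne0$. The zeros $y$ of $\Lambda$ in $F_i$ form a coset of $\ker L_i$, and they satisfy $B_2(y,R)\neq0$. So they are non-singular, and $F_i\subset H$ by (a). Thus $\ell$ vanishes on at least two fibres, while $B_1(y,\cdot)$ vanishes on only one. Both vanish on $R$, so $B_1(y,\cdot)$, $B_2(y,\cdot)$ and $\ell$ are independent. By (b), $Q_3$ equals $1$ on the whole coset. Hence $B_3$ vanishes on $\ker L_i$, which means that $B_3|_R\wedge L_i=0$ as alternating forms.

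Summing over $i$ gives $B_3|_R\wedge z=0$. So $Q_3$ is additive on $\ker z$, and the net vanishes on a subspace of codimension at most six. This contradicts Lemma \ref{min}(i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{rankone}]
Let $X$ be the set of non-trivial zeros of $\Lambda$ in the six-dimensional space $\bar V=V/R_\Lambda$, and let $Y\subset X$ be the set of non-singular ones. Since $w(\Lambda)\ge5$, the pencil vanishes on no plane of $\bar V$. So no two elements of $X$ are orthogonal for $\Lambda$, and $\#X\ge5$ by Corollary \ref{sumzero}. We claim that
\begin{equation}\label{Y}
\#Y\ge4,\quad\text{and}\quad X\subset\spn Y\ \text{ or }\ \dim\spn Y\ge5.
\end{equation}
All singular elements of $X$ lie in the radical of one member. That radical has dimension at most two in $\bar V$, so there are at most two of them. If there is at most one, then \eqref{Y} holds because $X$ adds up to zero. If there are two, say $s$ and $t$, then that member has rank four and the other members are indefinite on its radical $\spn{s,t}$. By Lemma \ref{affine}(ii), each of its five fibres meets $Y$. Hence $Y$, $s$ and $t$ span $\bar V$. As $s+t\in\spn Y$, the claim follows.

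Since $Y\ne\emptyset$, the form $Q_3|_{R_\Lambda}$ is definite, for otherwise Lemma \ref{affine}(ii) would give a zero of rank three. It is non-zero by Lemma \ref{min}(i). Its radical $W$ contains $x$, so $H$ contains $R_\Lambda$ and defines a hyperplane $\bar H$ of $\bar V$.

Suppose that $Q_3|_{R_\Lambda}$ has rank two. Then every element of $X$ lifts to a zero of the net. By (b), every element of $X\cap\bar H$ lies in the radical of some $Q_\lambda|_{\bar H}$, and $[\lambda]$ is the same for all of them because no two are orthogonal. This radical has dimension at most three, since $w(Q_\lambda)\ge3$. On the other hand $\#(X\cap\bar H)\ge5$ by (a), \eqref{Y} and Corollary \ref{sumzero}. Any five non-zero vectors of $\F_2^3$ include the three non-zero vectors of a plane, a contradiction.

So $Q_3|_{R_\Lambda}$ has rank one and $\dim W=N-7$. Every non-zero $x'\in W$ is a zero of rank one, to which (a) applies. Hence $x'\mapsto B_3(x',\cdot)$ embeds $W$ in the space of linear forms on $\bar V$ that vanish on $Y$. Suppose that $N\ge9$. Then \eqref{Y} gives $X\subset\spn Y$, so $B_3(W,X)=0$. Choose $e\in R_\Lambda\setminus W$. The form $B_3(e,\cdot)$ is defined on $\bar V$, and by Corollary \ref{sumzero} it vanishes at some $y\in X$. Then $Q_3$ is additive on $\spn y+R_\Lambda$, and the net vanishes on a subspace of codimension six. This contradicts Lemma \ref{min}(i), so $N=8$.

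Now the net vanishes on no plane. If $x'\neq x$ were a zero of rank one in $R_{\Lambda'}$, then $x$ and $x'$ would be orthogonal for $\Lambda+\Lambda'$. This forces $\Lambda'=\Lambda$ and $x'\in W=\spn x$, a contradiction.
\end{proof}

\section{Zeros of Rank Two}\label{sec-two}

Assume in this section that $N\ge9$. By Proposition \ref{rankone}, all non-trivial zeros in $V/U$ have rank two. For such a zero $x$ let
\[T_x=\{y: B_1(x,y)=B_2(x,y)=B_3(x,y)=0\},\]
a subspace of codimension two.

\begin{prop}\label{ranktwo}
Let $N\ge9$ and let $x\in R_\lambda$ be a zero of rank two. Then $R_\lambda\cap T_x$ has dimension at most three in $V/U$.
\end{prop}

We may take $Q_\lambda=Q_1$, and we write $R=R_1$. The letter $\theta$ will index the $q+1$ members of the pencil generated by $Q_2$ and $Q_3$. We begin with a lemma.

\begin{lemma}\label{noplane}
If $N\ge9$, then the net vanishes on no plane of $V/U$ contained in the radical of a member.
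\end{lemma}

\begin{proof}
Suppose that it vanishes on the plane $W=\spn{x_1,x_2}\subset R$. Put
\[M(y)=\begin{pmatrix}B_2(x_1,y)&B_2(x_2,y)\\B_3(x_1,y)&B_3(x_2,y)\end{pmatrix},\qquad D(y)=\det M(y).\]
Translating $y$ by $W$ leaves $Q_1(y)$ and $M(y)$ unchanged, and moves the vector $(Q_2(y),Q_3(y))$ through a coset of the column space of $M(y)$. Since there is no zero of rank three, $D$ vanishes at all non-singular zeros of $Q_1$.

There is no zero of rank one, so no entry of $M$ vanishes identically, even after row and column operations. It follows that $M$ vanishes on $\rad D$. Indeed, if $D(y)=0$ and $M(y)\neq0$, we may assume that $M(y)=\mathrm{diag}(1,0)$, and then the polar form of $D$ at $y$ is the lower right entry of $M$. In particular $D\ne0$. Also $w(D)\le2$, as $D$ vanishes where the first row does. So $D$ is not a multiple of $Q_1$. By Lemma \ref{determine}, $q=2$ and $Q_1$ has rank four.

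Let $B_D$ be the polar form of $D$. For $y_i\in F_i$ and $r\in R$ we have $0=D(y_i+r)=D(r)+B_D(y_i,r)$. Choosing the $y_i$ with sum zero and adding gives $D(r)=0$. Hence $r$ is orthogonal to all fibres, and $R\subset\rad D$. So $M$ vanishes on $R$ and has a constant value $M_i$ on $F_i$. The matrices $M_i$ are singular and add up to zero.

Each of the three $\theta$ spans the left kernel of some non-zero $M_i$. If not, then after a row operation every $M_i$ has a zero row. The five first rows span $\F_2^2$ and add up to zero, so at least three of them are non-zero. The same holds for the second rows, which is impossible.

Let $\theta$ span the left kernel of $M_i$, and suppose that $Q_\theta|_R$ is indefinite. Then there is $y\in F_i$ with $Q_\theta(y)=0$ and $B_\theta(y,R)\ne0$. A translate of $y$ by $W$ has the same properties and is a zero of the net. At this zero the gradient of $Q_1$ is non-zero and vanishes on $R$. The gradient of $Q_\theta$ vanishes on $W$ but not on $R$, and that of $Q_{\theta'}$, $\theta'\neq\theta$, does not vanish on $W$. So the zero has rank three. We conclude that all three forms $Q_\theta|_R$ are definite. By Lemma \ref{three} the net vanishes on a subspace of codimension at most six, contradicting Lemma \ref{min}(i).
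\end{proof}

\begin{proof}[Proof of Proposition \ref{ranktwo}]
Put $T=T_x$, $S=R\cap T$, $\ell_\theta=B_\theta(x,\cdot)$ and $H_\theta=\ker\ell_\theta$. Suppose that $\dim S\ge4$. The forms $Q_\theta$ descend to $S/\spn x$, where they have no non-trivial common zero by Lemma \ref{noplane}. By Lemma \ref{three}, at most two of the forms $Q_\theta|_S$ are definite.

Let $y\in H_\theta\setminus T$ be a non-singular zero of $Q_1$. Then
\begin{equation}\label{translate}
Q_\theta(y)=0\quad\text{implies}\quad B_\theta(y,S)=0.
\end{equation}
Otherwise some $y+tx$ would be a zero of the net, and restricting its gradients to $\spn x\subset S\subset V$ would show that it has rank three.

Take $\theta$ with $Q_\theta|_S$ indefinite. By \eqref{translate} and Lemma \ref{affine}(ii), $Q_1$ has no non-singular zero in $H_\theta\setminus T$. By Lemma \ref{affine}(i), $Q_1|_{H_\theta}$ is definite. Since $w(Q_1)\ge3$, this forces $Q_1$ to have rank four and $H_\theta$ to be the $B_1$-orthogonal of a non-singular zero $v$. The zeros of $Q_1$ in $H_\theta$ form the subspace $R+\spn v$. It is spanned by non-singular zeros of $Q_1$, so it lies in $T$. Hence $R+\spn v$ is the set of zeros of $Q_1$ in $T$. This set does not depend on $\theta$, and it determines $H_\theta$. So only one $\theta$ is of this kind.

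It follows that $q=2$, that $Q_1$ has rank four and that $S=R$. Let $Q_2$ be the member which is indefinite on $R$, and let $v\in F_5$. The space $R/\spn x$ has dimension $N-5\ge4$, and the two definite forms $Q_3$ and $Q_2+Q_3$ have no non-trivial common zero in it. So its dimension is four and both forms have rank two on it. Thus $R''=\rad(Q_3|_R)$ has dimension three, and $Q_2$ is anisotropic on $R''/\spn x$.

The form $\ell_2$ equals $1$ on $F_1,\dots,F_4$. The form $\ell_3$ vanishes on $R\cup F_5$ and differs from $0$ and $\ell_2$. So it vanishes on exactly two other fibres, say $F_1$ and $F_2$. By Lemma \ref{affine}(iii), $Q_3$ has a zero $y\in F_1$, and by \eqref{translate} it vanishes on $y+R''$. Each of the four cosets of $\spn x$ in $y+R''$ contains exactly one zero of $Q_2$. This gives four zeros $y_1,\dots,y_4$ of the net, whose sum is $0$ or $x$. If the sum were $0$, we would have
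\[0=\sum Q_2(y_i)=B_2(y_1+y_2,\,y_1+y_3)=1.\]
So the sum is $x$.

The three gradients at $y_i$ are dependent, and only that of $Q_2$ is non-zero at $x$. Hence $B_3(y_i,\cdot)$ is a multiple of $B_1(v_1,\cdot)$. Summing over $i$ gives $\ell_3=B_1(v_1,\cdot)$. But the left side vanishes on $F_2$ and the right side does not.
\end{proof}

\begin{cor}\label{large}
Let $N\ge9$. Every member of the net has rank at least $N-5$. If $x\in R_\lambda$ is a zero of rank two, then $Q_\lambda|_{T_x}$ has rank at least two.
\end{cor}

\begin{proof}
If $\dim R_\lambda\ge6$, then $R_\lambda$ contains a non-trivial zero $x$ of the net by Lemma \ref{CW}. Then $\dim(R_\lambda\cap T_x)\ge4$, contrary to Proposition \ref{ranktwo}.

Suppose that $Q_\lambda|_{T_x}$ has rank at most one. Then $Q_\lambda$ has rank at most five, and it vanishes on a subspace $T'\subset T_x$ of codimension three in $V$. It also vanishes on $T'+R_\lambda$, so $R_\lambda\subset T'$ because $w(Q_\lambda)\ge3$. Again $\dim(R_\lambda\cap T_x)\ge N-5\ge4$.
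\end{proof}

\section{Outline of the Proof of Theorem \ref{main}}

By Corollary \ref{orders} we have $N\ge8$. Section \ref{counting} excludes $N\ge10$ by counting the zeros of the net in two ways.

For $N=8,9$ the space $U$ has dimension at least four. Its variables are invisible modulo $\pi$, but they act modulo $\pi^2$ through the forms $P_\lambda$. Section \ref{lifting} uses them to show that a zero $x\in R_\lambda$ of rank two cannot satisfy $P_\lambda(x)=0$. Section \ref{final} then finds a zero with exactly this property.

\section{Counting Zeros}\label{counting}

Suppose that $N\ge10$, and work once more in $V/U$. Let $\rho_\lambda$ be the rank of $Q_\lambda$, and let $\nu_\lambda$ be the number of projective zeros of the net in $R_\lambda$. Every non-trivial zero lies in exactly one $R_\lambda$. So \eqref{identity} gives
\[1+(q-1)\sum_{[\lambda]}\nu_\lambda=q^{N-3}\Big(1+\sum_{[\lambda]}\gamma(Q_\lambda)\Big),\]
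where the sums have $q^2+q+1$ terms. By \eqref{bias} this becomes
\begin{equation}\label{count}
\sum_{[\lambda]}c_\lambda=[N-3],\qquad c_\lambda=\nu_\lambda-\epsilon(Q_\lambda)\,q^{N-3-\rho_\lambda/2}.
\end{equation}
We show that the left side is in fact smaller.

We have $\rho_\lambda\ge N-5$ by Corollary \ref{large}. By Lemma \ref{noplane}, the bounds of Lemma \ref{cap} apply to $\nu_\lambda$ with $d=N-\rho_\lambda$. Moreover $\dim R_\Lambda\le2$ for every pencil $\Lambda$, because a member outside $\Lambda$ has no non-trivial zero in $R_\Lambda$. Call a member \emph{heavy} if it is elliptic of rank six, and let $h$ be the number of heavy members. Call a pencil \emph{full} if it has at least three heavy members. A full pencil has order at most eight by Lemma \ref{three}.

\subsection{} Let $N\ge12$.

All ranks are at least seven, so $c_\lambda\le[N-7]+q^{N-7}=[N-6]$. Hence $\sum c_\lambda<q^3[N-6]<[N-3]$.

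\subsection{} Let $N=11$.

All ranks are at least six. No pencil is full, and each member lies in $q+1$ pencils, so $h\le q+2$. We have $c_\lambda\le q^5+[4]+1$ for heavy members and $c_\lambda\le q^4+q+2$ for the others. Therefore
\begin{align*}
\sum c_\lambda&\le(q+2)(q^5+[4]+1)+(q^2-1)(q^4+q+2)\\
&=2q^6+2q^5+4q^3+5q^2+3q+2.
\end{align*}
This is less than $[8]$ for $q\ge3$, and for $q=2$ it equals $252<255$.

\subsection{} Let $N=10$.

All ranks are at least five. A heavy member has $c_\lambda=q^4+\nu_\lambda$, and every other member has $c_\lambda\le[4]+1\le q^4$.

A heavy member lying in two full pencils has $\nu_\lambda=0$. To see this, let the member be $Q_1$ and let the pencils be generated by $Q_1,Q_2$ and by $Q_1,Q_3$. Their radicals are planes $S_2$ and $S_3$ which meet trivially, so $R_1=S_2\oplus S_3$. For $s_j\in S_j$ we have $Q_2(s_2+s_3)=Q_2(s_3)$ and $Q_3(s_2+s_3)=Q_3(s_2)$. These vanish only when $s_2=s_3=0$.

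If some heavy member lies in at most one full pencil, then $h\le2q+1$. So for $h>2q+1$ we always have $c_\lambda\le q^4$, and $\sum c_\lambda\le q^4[3]<[7]$. If $h\le2q+1$ and $q\ge3$, then
\begin{align*}
\sum c_\lambda&\le(2q+1)(q^4+[3]+1)+(q^2-q)([4]+1)\\
&=3q^5+q^4+2q^3+4q^2+3q+2<[7].
\end{align*}

Finally let $q=2$ and $h\le5$, so that $[7]=127$. The sharper bounds of Lemma \ref{cap} give $c_\lambda\le22$ for heavy members and $c_\lambda\le11$ for the others. For $h\le4$ the sum is at most $121$. For $h=5$, the pencil spanned by the two members which are not heavy contains one heavy member, and the other two pencils through that member are full. The sum is then at most $16+4\cdot22+2\cdot11=126$.

In every case \eqref{count} fails. Therefore $N=8$ or $N=9$.

\section{Lifting Singular Zeros}\label{lifting}

We return to $V=k^{13}$, where now $\dim U=13-N$ is $4$ or $5$.

\begin{prop}\label{lift}
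If $x\in R_\lambda$ is a zero of rank two, then $P_\lambda(x)\ne0$.
\end{prop}

Assume that $x\in R_1$, and put $T=T_x$ and $\ell_j=B_j(x,\cdot)$. Choose $\eta_2,\eta_3\in V$ with $\ell_i(\eta_j)=\delta_{ij}$. We use the same letter for a vector of $V$ and for a fixed lift to $\OO^{13}$, and we write $b_j$ for the polar form of $f_j$. Given $e_1,\dots,e_m\in U$, put $\xi=x+\sum s_ie_i$. Then
\begin{equation}\label{expand}
\pi^{-1}f_j(\xi+\pi\eta)=\pi^{-1}f_j(\xi)+b_j(\xi,\eta)+\pi f_j(\eta)
\end{equation}
is a polynomial in $s$ and $\eta$ with coefficients in $\OO$, and $b_1(\xi,\eta)$ is divisible by $\pi$. For $j=1$ the polynomial \eqref{expand} reduces to $P_1(\xi)$. For $j=2,3$ it reduces to $p_j(s)+\ell_j(\eta)$, where $p_j$ has degree at most two and quadratic part $P_j(\sum s_ie_i)$. The vector $\xi+\pi\eta$ is primitive for all integral $s$ and $\eta$, so the three polynomials have no common zero over $\OO$.

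\begin{lemma}\label{both}
The forms $P_1|_U$ and $Q_1|_T$ do not both have rank at least two.
\end{lemma}

\begin{proof}
Suppose that they do. Choose planes $\spn{e_1,e_2}\subset U$ and $\spn{\tau_1,\tau_2}\subset T$ on which the polar forms of $P_1$ and $Q_1$, respectively, are non-degenerate. Put
\[\eta=t_1\tau_1+t_2\tau_2+a_2\eta_2+a_3\eta_3.\]
For $j=2,3$ the polynomial \eqref{expand} is congruent to $p_j(s)+a_j$ modulo $\pi$. By successive approximation we can make both vanish, with $a_j\equiv-p_j(s)\pmod\pi$ lying in the ring $\OO\spn{s,t}$ of power series whose coefficients tend to zero. For $j=1$ the polynomial \eqref{expand} then becomes a series $g\in\OO\spn{s,t}$ of the shape
\begin{equation}\label{shape}
g\equiv\alpha(s)+\pi\big(\beta(t)+\mu(s,t)\big)\pmod{\pi^2}.
\end{equation}
Here $\alpha$ is a quadratic polynomial whose quadratic part $\alpha_2$ is non-degenerate modulo $\pi$, the quadratic form $\beta$ is non-degenerate modulo $\pi$, and $\mu$ is a polynomial of degree at most one in $t$.

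We show that every series of this shape has a zero in $\OO^4$, which is the desired contradiction. As in Lemma \ref{affine}(iii), there is $s_0$ with $\alpha(s_0)\equiv0\pmod\pi$. If $\nabla\alpha(s_0)\not\equiv0$, Hensel's lemma gives a zero. Otherwise
\[\pi^{-1}g(s_0+\pi s,t)\equiv\big(\pi^{-1}\alpha(s_0)+\beta(t)+\mu(s_0,t)\big)+\pi\big(\alpha_2(s)+\mu'(s,t)\big)\]
modulo $\pi^2$, where $\mu'$ is a polynomial of degree at most one in $s$. This has the shape \eqref{shape} with $s$ and $t$ exchanged, so the step can be repeated. If it never ends, then $g$ takes arbitrarily small values on the compact set $\OO^4$, and again it has a zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
Suppose that $P_1(x)=0$. If $P_1$ were indefinite on $\spn x+U$, take $e_1,\dots,e_m$ to be a basis of $U$. Lemma \ref{affine}(ii) would give a non-singular common zero of the reductions of \eqref{expand}, and Hensel's lemma would lift it. So $P_1$ is definite on $\spn x+U$, and its radical there is $\spn x+U_0$, where $U_0=\rad(P_1|_U)$. By Lemma \ref{min}(ii), $\dim U_0\le3$.

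Thus $P_1|_U$ has rank two if $N=8$, and rank one or two if $N=9$. Also $Q_1|_T\neq0$, since $w(Q_1)\ge3$. By Lemma \ref{both} and Corollary \ref{large}, only two cases remain:
\begin{enumerate}
\item[(i)] $N=9$, $P_1|_U$ has rank one, and $Q_1|_T$ has rank at least two.
\item[(ii)] $N=8$, $P_1|_U$ has rank two, and $Q_1|_T$ has rank one.
\end{enumerate}
In both cases $\dim U_0=3$. By Lemma \ref{min}(ii) with $m=3$, the forms $P_2$ and $P_3$ have no non-trivial common zero in $U_0$. Hence they are linearly independent on $U_0$, and for $q=2$ they are not both additive there.

Let $e_1,e_2,e_3$ be a basis of $U_0$. For $j=1$ the polynomial \eqref{expand} is now divisible by $\pi$. Divide it by $\pi$, reduce, and solve the other two congruences by substituting
\[\eta=\tau-p_2(s)\eta_2-p_3(s)\eta_3,\qquad\tau\in T.\]
We obtain a polynomial $G(s,\tau)=Q_1(\tau)+L_s(\tau)+C(s)$ on $k^3\times T$, where
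\[L_s(\tau)\equiv\pi^{-1}b_1(\xi,\tau)-p_2(s)B_1(\eta_2,\tau)-p_3(s)B_1(\eta_3,\tau).\]
For fixed $\tau$, this is a polynomial in $s$ of degree at most two, with quadratic part
\begin{equation}\label{leading}
-B_1(\eta_2,\tau)\,P_2|_{U_0}-B_1(\eta_3,\tau)\,P_3|_{U_0}.
\end{equation}
By Hensel's lemma, $G$ has no non-singular zero over $k$. Apply Lemma \ref{affine}(ii) to the homogenization of $G(s,\cdot)$. It shows that $Q_1|_T$ is definite and that $L_s$ vanishes on $T'=\rad(Q_1|_T)$ for every $s\in k^3$.

First assume that $q\ge3$ or that we are in case (i). We claim that for $\tau'\in T'$ the polynomial $L_s(\tau')$ in $s$ is zero. For $q\ge3$ this holds because it vanishes on $k^3$. In case (i), for every $s\in k^3$ there is $\tau$ with $G(s,\tau)=0$, by Lemma \ref{affine}(iii). We have the identity $G(s,\tau+\tau')=G(s,\tau)+L_s(\tau')$, and both $(s,\tau)$ and $(s,\tau+\tau')$ are singular zeros of $G$. So $L_s(\tau')$ vanishes on $k^3$ together with its partial derivatives, which proves the claim also for $q=2$.

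By \eqref{leading} and the independence of $P_2$ and $P_3$, we get $B_1(\eta_j,T')=0$ for $j=2,3$. Hence $T'\subset R_1\cap T$. In case (i), $T'$ has codimension four, so $\dim T'/U=5$. This contradicts Proposition \ref{ranktwo}. In case (ii), $T'$ has codimension three, which contradicts Corollary \ref{orders}.

Second assume that $q=2$ and that we are in case (ii). Write $Q_1|_T=z^2$. Then $B_1$ vanishes on $T$, and $L_s\in\{0,z\}$ for every $s$. The forms $B_1(\eta_2,\cdot)$ and $B_1(\eta_3,\cdot)$ are independent on $T$, since otherwise $Q_1$ would be additive on a hyperplane and $w(Q_1)\le2$. If $L_s=z$ for all $s$, then \eqref{leading} is additive for every $\tau\in T$. This makes both $P_2$ and $P_3$ additive on $U_0$, which is false.

So $L_s=0$ for some $s$. Choose $\tau$ with $G(s,\tau)=0$, lift $s$ and $\eta$ to $\OO$, and put $y=\xi+\pi\eta$. Then
\[\pi^3\mid f_1(y),\qquad \pi^2\mid f_2(y),\qquad\pi^2\mid f_3(y),\qquad\pi\mid b_1(y,\cdot).\]
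For a lift of any $\tau'\in T$ we also have $\pi\mid b_2(y,\tau')$, $\pi\mid b_3(y,\tau')$ and
\[\pi^{-1}b_1(y,\tau')\equiv L_s(\tau')+B_1(\tau,\tau')=0\pmod\pi.\]
The reduction of $y$ is a non-zero vector of the ten-dimensional space $T'$, on which $Q_1$ vanishes. Choose a basis of $\OO^{13}$ which starts with $y$ and whose first ten vectors reduce to a basis of $T'$. Multiply the variables by $\pi^{a_i}$, where
\[a_1=0,\qquad a_2=\dots=a_{10}=1,\qquad a_{11}=a_{12}=a_{13}=2.\]
By the divisibilities above, $f_1$ becomes divisible by $\pi^3$, and $f_2,f_3$ become divisible by $\pi^2$. Since $6\cdot15<13\cdot7$, this contradicts \eqref{minimal}.
\end{proof}

\section{Zeros Modulo $\pi^2$}\label{final}

Call a member $Q_\lambda$ \emph{thin} if $P_\lambda|_U$ has rank at most one. If $x\in R_\lambda$ is a zero of rank two, then so is every vector of $x+U$. By Proposition \ref{lift}, $P_\lambda$ has no zero in $x+U$. Lemma \ref{affine}(iii) then shows that $Q_\lambda$ is thin.

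We may assume that $Q_1,\dots,Q_m$ is a maximal independent set of thin members. The common zeros of $P_1,\dots,P_m$ in $U$ form a subspace $U_1$ of codimension $c\le m$ in $U$. By Lemma \ref{min}(ii), or trivially if $m=0$, we have
\begin{equation}\label{thin}
N+c\ge2m+7.
\end{equation}
Hence $m\le N-7$, and $m=2$ forces $N=9$ and $c=2$. Choose complements so that $V=V'\oplus U$ and $U=U'\oplus U_1$. There are three cases.

\subsection{} Suppose that there is a zero of rank one.

By Proposition \ref{rankone} it is unique modulo $U$, and $q=2$, $N=8$. By Corollary \ref{sumzero}, its representative $x\in V'$ is the sum of the other non-trivial zeros $y\in V'$, and their number is even. These have rank two. So $m=1$ and they all lie in $R_1$, as does $x$.

Let $B_P$ be the polar form of $P_1$. For each $y$ and all $u\in U$ we have $P_1(y+u)=P_1(y)=1$, so $B_P(y,u)=P_1(u)$. Summing over $y$ gives $B_P(x,U)=0$. Since $P_1$ is additive on $U$, it is additive on the six-dimensional space $\spn x+U$. It therefore vanishes on a subspace of $\spn x+U$ of codimension at most eight in $V$. This contradicts Lemma \ref{min}(ii).

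\subsection{} Suppose that there is no zero of rank one, and that $Q_1,\dots,Q_m$ are the only thin members.

Extend $P_1,\dots,P_m$ in any way to quadratic forms on $V$. By \eqref{thin}, the space $V'\oplus U'$ has dimension greater than $2(m+3)$. So it contains a non-trivial common zero $x$ of
\[Q_1,\ Q_2,\ Q_3,\ P_1,\ \dots,\ P_m.\]
We have $x\notin U$, since $U'\cap U_1=0$. Thus $x$ is a zero of rank two, and it lies in the radical $R_j$ of a thin member. But $P_j(x)=0$, contradicting Proposition \ref{lift}.

\subsection{} Suppose that there is no zero of rank one, and that there is a further thin member.

Then $m=2$, $N=9$ and $c=2$. Choose a basis $e_1,e_2$ of $U'$ such that $P_i(u_1e_1+u_2e_2)=a_iu_i^2$ with $a_i\neq0$, for $i=1,2$. A third member of this pencil has rank at most one, so $q$ is even. For $x\in V'$ let $\beta_{ij}(x)$ be the reduction of $\pi^{-1}b_i(x,e_j)$. For fixed lifts of the $e_j$, this is a linear form in $x$. Define a map $\varphi_x:k^2\to k^2$ by
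\[\varphi_x(u)=\big(a_iu_i^2+\beta_{i1}(x)u_1+\beta_{i2}(x)u_2\big)_{i=1,2}.\]
As $q$ is even, $\varphi_x$ is a homomorphism of additive groups.

The equations $Q_1(x)=Q_2(x)=Q_3(x)=0$ and $\varphi_x(u)=0$ are given by five quadratic forms in eleven variables. By Lemma \ref{CW}, the sum of $\#\ker\varphi_x$ over the zeros $x\in V'$ of the net is even. The term $x=0$ equals $1$. So for some non-trivial zero $x\in V'$ the kernel has odd order, and $\varphi_x$ is bijective.

This zero has rank two. It lies in $R_\lambda$ for a thin member, and so $\lambda=(\lambda_1,\lambda_2,0)$. Since
\[P_\lambda(x+u_1e_1+u_2e_2)=P_\lambda(x)+(\lambda_1,\lambda_2)\cdot\varphi_x(u),\]
the form $P_\lambda$ has a zero in $x+U$. This contradicts Proposition \ref{lift}, and Theorem \ref{main} is proved. \qed

\end{document}
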